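\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Nonlocal phase transitions on the line]{Failure of rigidity for nonlocal phase transitions on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $s\in(0,1)$ we find a polynomial double well potential $W$ for which the autonomous equation
$$\triangle^s u=W'(u) \quad \mbox{in} \quad \R$$
has bounded solutions that follow any prescribed sequence of $0$'s and $1$'s. This disproves the conjecture that all bounded solutions on the line are layers, ground states or periodic.
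\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the classification of the bounded solutions of
\be\label{eq}
\triangle^s u=W'(u) \quad \mbox{in} \quad \R, \qquad s\in(0,1).
\ee
Here $\triangle^s$ is the operator with symbol $-|\xi|^{2s}$. Other normalizations differ by a dilation in $x$. By a double well potential we mean a function $W\in C^2([-1,1])$ with
$$W(\pm1)=W'(\pm1)=0, \qquad W''(\pm1)>0, \qquad W>0 \quad\mbox{in $(-1,1)$}.$$

The rigidity theorems related to De Giorgi's conjecture reduce the equation in $\R^n$ to \eqref{eq}. Savin \cite{S1}, \cite{S2} showed that minimizers depend on one variable if $s\ge 1/2$ and $n\le7$, and we refer to \cite{DSV}, \cite{DSTV} for $s<1/2$. On the line the nonconstant minimizer is unique up to translations and reflection, and it is monotone, see \cite{CSo}, \cite{CS2}, \cite{PSV}.

Much less is known about the other solutions of \eqref{eq}. When $s=1$ the phase plane shows that a bounded solution is a \emph{layer} (monotone), a \emph{ground state} (even about a point and monotone on each side of it), or \emph{periodic}. It has been conjectured that the same three possibilities exhaust the bounded solutions for every $s\in(0,1)$, see Section 5 of Cabr\'e's survey \cite{C}. We show that this is false for every $s$, and that the set of solutions can be as rich as the set of all binary sequences.

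\begin{defn}\label{code}
We say that $W$ \emph{codes all sequences} if there are constants $t_0$, $0<\ell_0<\ell_1$ and $0<\tau_0<\tau_1$ such that for each $\omega\in\{0,1\}^{\Z}$ there is a solution $u:\R\to(-1,1)$ of \eqref{eq} with the following properties:

1) $\{u=t_0\}=\{z_k\}_{k\in\Z}$, with $\ell_0\le z_{k+1}-z_k\le\ell_1$, and $(-1)^k(u-t_0)>0$ in $(z_k,z_{k+1})$;

2) the maximum of $|u-t_0|$ in $[z_k,z_{k+1}]$ is at most $\tau_0$ if $\omega_k=0$, and at least $\tau_1$ if $\omega_k=1$;

3) if $\omega$ is periodic then so is $u$.
\end{defn}

\begin{thm}\label{TM}
Let $s\in(0,1)$. There is an even polynomial double well potential $W$, whose only critical points in $[-1,1]$ are $-1$, $0$, $1$, that codes all sequences with $t_0=0$.
\end{thm}

The sequence $\omega$ can be read from $u$ up to a shift. Hence a nonperiodic $\omega$ gives a nonperiodic solution with infinitely many sign changes. The periodic repetition of $001011$ is not a shift of its mirror image, and it gives a solution that is not even about any point.

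\begin{cor}
For the potential of Theorem \ref{TM}, equation \eqref{eq} has a continuum of bounded solutions, distinct up to translations, which are not layers, ground states or periodic. It also has periodic solutions with no axis of symmetry.
\end{cor}

The potentials with this behavior are not exceptional.

\begin{thm}\label{TD}
Let $s\in(0,1)$. In the class of double well potentials, those that code all sequences contain a set which is open in $C^2$ and dense in $C^{1,\alpha}$ for every $\alpha<1$.
\end{thm}

The conjecture is true for $s=1/2$ and two integrable nonlinearities. These are the Benjamin--Ono equation, by Amick and Toland \cite{AT}, and the Peierls--Nabarro equation, by Toland \cite{T}. For general $s$, several features of the phase plane are known to survive. There is a conserved Hamiltonian \cite{CSo}, \cite{CS1}, ground states of power nonlinearities are unique \cite{FL}, and periodic constrained minimizers are even \cite{CCM}. Chaotic orbits for fractional equations were constructed by Dipierro, Patrizi and Valdinoci \cite{DPV}, but there the potential is modulated in $x$, and the modulation selects the location of the transitions. In our case the equation is autonomous.

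We mention two limitations. Our results say nothing about the cases of De Giorgi's conjecture that remain open for $s<1/2$. They also do not decide the classification on the line for the particular potential $\frac14(1-u^2)^2$, although by Theorem \ref{TD} it fails for potentials arbitrarily close to this one in $C^{1,\alpha}$.

The construction is based on the slow decay of the tails. Consider a chain of transitions between two phases, at distances of order $L$ from each other. Neighboring transitions attract with a force of order $L^{-2s}$, and between them $u$ stays at distance of order $L^{-2s}$ from the phase. We design $W$ so that in this range of values $u$ may, but need not, develop a bump of unit width. The bump acts on the transitions with a force of order $L^{-1-4s}$, which is negligible. Thus it can be inserted or omitted in each interval independently. When $s=1$ the tails are exponential, the two forces are comparable, and this freedom disappears.

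The proof has three parts: 1) estimates for a nonlinearity that is linear except for jumps, a device that goes back to McKean \cite{M} and Amari \cite{A}; 2) a smoothing of the jumps; 3) a fixed point argument of Poincar\'e--Miranda type in infinitely many variables. The equilibrium equations for the transitions are degenerate, since the chain can be bent slowly. We avoid this difficulty by prescribing instead the value of the Hamiltonian in each interval.

Section 2 collects the properties of the resolvent and of the Hamiltonian. The three parts above occupy Sections 3, 4 and 5.

\section{Notation and preliminaries}

Positive constants depending only on $s$ are denoted by $c$, $C$ and are called universal. We write $A\sim B$ if $cB\le A\le CB$. The distributional derivative of a function $\mu$ is denoted by $D\mu$.

Let $G$ be the function with Fourier transform $(1+|\xi|^{2s})^{-1}$. If $q$ is bounded then $u=G*q$ solves $u-\triangle^su=q$. For $x>0$ we write
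$$G(x)=\frac1\pi\,\mathrm{Re}\int_0^\infty\frac{e^{i\xi x}}{1+\xi^{2s}}\,d\xi,$$
and we rotate the path of integration to the positive imaginary axis. This gives the classical representation
\be\label{G}
G(x)=\int_0^\infty\frac t2\,e^{-t|x|}\,d\nu(t),\qquad
d\nu=\frac{2\sin\pi s}{\pi}\,\frac{t^{2s-1}\,dt}{1+2t^{2s}\cos\pi s+t^{4s}}.
\ee
Thus $G$ is even and positive, $\int G=1$, $\nu$ is a probability measure, and $G$ and $|G'|=-G'$ are strictly decreasing in $(0,\infty)$. The density of $\nu$ is comparable to $t^{2s-1}(1+t^{4s})^{-1}$, hence
\be\label{tail}
\int_x^\infty G\sim x^{-2s},\qquad G(x)\sim x^{-1-2s},\qquad |G'(x)|\sim x^{-2-2s}\qquad\mbox{for $x\ge1$}.
\ee
For the same reason $G(x/2)\le CG(x)$ for all $x$. In the convolution $G*G(x)$ one of the two arguments is at least $|x|/2$ in absolute value, so
\be\label{GG}
G*G(x)\le2G(x/2)\le CG(x).
\ee

In the rest of this section $\mu$ and $e$ denote functions on $\R$ such that
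$$|\mu|\le2,\qquad\sup_x|D\mu|([x,x+1])<\infty,\qquad \|e\|_{C^1(\R)}\le\delta,$$
with $\delta$ smaller than a universal constant.

\begin{lem}\label{l1}
There is a unique bounded solution $u$ of
\be\label{ue}
u=G*(\mu+e(u)).
\ee
It is locally absolutely continuous, and
\be\label{du}
|u-G*\mu|\le\delta,\qquad|u'-G*D\mu|\le C\delta\,G*|D\mu|\quad\mbox{a.e.}
\ee
If $\mu_i\to\mu$ a.e., then the corresponding solutions converge locally uniformly.
\end{lem}

\begin{proof}
The right hand side of \eqref{ue} is a contraction in $L^\infty$. This gives existence, uniqueness and the first estimate. The solutions are equicontinuous, so the last statement follows from uniqueness.

Let $\Delta_h$ denote the increment with step $h>0$. Then
$$|\Delta_hu|\le G*|\Delta_h\mu|+\delta\,G*|\Delta_hu|.$$
We iterate this inequality and use \eqref{GG} to find
$$|\Delta_hu(x)|\le2\,G*|\Delta_h\mu|(x)\le2\int_x^{x+h}G*|D\mu|.$$
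Hence $u$ is locally absolutely continuous and $|u'|\le2\,G*|D\mu|$. Since $u'=G*D\mu+G*(e'(u)u')$, the second estimate follows from \eqref{GG}.
\end{proof}

Let $u$ solve \eqref{ue}, and put $q:=\mu+e(u)$. We define
$$E(x):=\int_0^\infty\!\!\int_0^\infty q(x-y)\,q(x+z)\,|G'(y+z)|\,dy\,dz,$$
$$H[\mu,e](x):=E(x)-\mu(x)u(x)-\int_0^{u(x)}e(t)\,dt+\frac12.$$
The next lemma is a version of the Hamiltonian identity of \cite{CSo}, \cite{CS1}.

\begin{lem}[Hamiltonian]\label{l2}
1) If $\mu$ is continuous at $x_1<x_2$, then $H=H[\mu,e]$ satisfies
$$H(x_2)-H(x_1)=-\int_{x_1}^{x_2}u\,dD\mu.$$

2) If $|\mu(x)|=1$, then
$$H[\mu,0](x)=\int_0^\infty\!\!\int_0^\infty\big(\mu(x-y)-\mu(x)\big)\big(\mu(x+z)-\mu(x)\big)|G'(y+z)|\,dy\,dz.$$

3) If $\tilde\mu$ is another such function and $\tilde\mu(x)=\mu(x)$, then
$$\big|H[\mu,e](x)-H[\tilde\mu,0](x)\big|\le C\big(\delta+G*|\mu-\tilde\mu|(x)\big).$$
\end{lem}

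\begin{proof}
Set
$$l_t(x):=\int_0^\infty te^{-ty}q(x-y)\,dy,\qquad r_t(x):=\int_0^\infty te^{-ty}q(x+y)\,dy.$$
By \eqref{G},
$$u=\frac12\int(l_t+r_t)\,d\nu,\qquad E=\frac12\int l_tr_t\,d\nu.$$
We have $l_t'=t(q-l_t)$ and $r_t'=t(r_t-q)$, and therefore
$$(l_tr_t)'=q\,(l_t+r_t)'.$$
By Lemma \ref{l1} the mass of $|Dq|$ on unit intervals is bounded. Thus the functions $(l_t+r_t)'=te^{-t|\cdot|}*Dq$ are bounded in $L^1_{loc}$, uniformly in $t$. We integrate against $\nu$ and obtain $E'=qu'$. It follows that $DH=-u\,D\mu$, which is 1).

Parts 2) and 3) follow from the definition of $H$, the first estimate in \eqref{du}, and the identities
$$\int_0^\infty|G'(y+z)|\,dz=G(y),\qquad\int_0^\infty G=\frac12.$$
\end{proof}

\section{Step configurations}

We fix a sequence $\omega\in\{0,1\}^\Z$. None of the constants below depends on it. We will choose universal constants $c_0$, $b$, $\gamma$, $\theta$, $K$, $w_0$, $R$ in this order, and then a large number $L$. We set
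$$\eps:=L^{-2s},\qquad a:=K\eps,\qquad T:=1-\gamma\eps,\qquad\sigma_k:=(-1)^k.$$

A \emph{configuration} $\lambda$ consists of numbers
$$g_k\in[L,bL]\quad\mbox{for all $k$},\qquad\rho_k\in[0,1],\quad w_k\in[w_0,1]\quad\mbox{for all $k$ with $\omega_k=1$}.$$
These determine the points and the intervals
$$z_0=0,\qquad z_{k+1}=z_k+g_k,\qquad I_k:=(z_k,z_{k+1}),\qquad x_k:=z_k+\theta L/2,$$
and, when $\omega_k=1$,
$$p_k:=z_k+\theta L+\rho_k(g_k-2\theta L),\qquad J_k:=(p_k-w_k,p_k+w_k).$$
We define
$$\chi:=\sum_k\sigma_k\mathbf 1_{I_k},\qquad\mu_\lambda:=\chi+a\sum_{\omega_k=1}\sigma_k\mathbf 1_{J_k},\qquad v:=G*\chi,\qquad u_\lambda:=G*\mu_\lambda.$$
We call the term $a\sigma_k\mathbf 1_{J_k}$ the bump in $I_k$, and we let $d(x)$ be the distance from $x$ to the set $\{z_k\}$. First we estimate the chain without bumps.

\begin{lem}\label{l3}
There are universal constants $c_0$, $b>1$, $\gamma$, $\theta<1/4$, $C_1$ such that for all large $L$:

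1) in $I_k$ we have $H[\chi,0]\ge3c_0\eps$ if $g_k=L$, and $H[\chi,0]\le c_0\eps$ if $g_k=bL$;

2) $\sigma_kv\le1-3\gamma\eps$ in $I_k$;

3) $\sigma_kv'\ge c\,\eps/L$ if $0<|x-z_k|\le2\theta L$;

4) $\sigma_kv\ge1-C_1\eps$ and $|v'|\le C_1\eps/L$ in $I_k\cap\{d\ge\theta L/2\}$.
\end{lem}

\begin{proof}
Let $x\in I_k$. In Lemma \ref{l2} part 2) the integrand for $\chi$ equals $4|G'(y+z)|$ if $\chi=-\sigma_k$ at both $x-y$ and $x+z$, and it vanishes otherwise. If $g_k=L$ we keep only the points within distance $L$ of $I_k$, and we get
$$H[\chi,0](x)\ge4L^2|G'(3L)|\ge3c_0\eps$$
with $c_0$ independent of $b$. In general
$$H[\chi,0](x)\le4\int_{g_k}^\infty G\le Cg_k^{-2s},$$
and 1) follows if $b$ is large.

Next,
$$1-\sigma_kv(x)=2\int_{\{\chi=-\sigma_k\}}G(x-y)\,dy.$$
This is at least $2L\,G((b+1)L)$ and at most $4\int_{d(x)}^\infty G$. By \eqref{tail} we obtain 2) and the first inequality in 4).

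Finally
$$v'(x)=2\sum_j\sigma_jG(x-z_j).$$
On each side of $x$ this is an alternating series with decreasing terms. Hence $|v'|\le4G(d)$, which completes 4). If $0<|x-z_k|\le2\theta L$, then the other points $z_j$ are at distance at least $L/2$ from $x$, and
$$\sigma_kv'(x)\ge2G(2\theta L)-4G(L/2).$$
By \eqref{tail} this gives 3), provided that $\theta$ is small and $L\ge1/\theta$.
\end{proof}

A single bump produces a multiple of the even function
$$n_w:=G*\mathbf 1_{(-w,w)},\qquad n_w'(y)=G(y+w)-G(y-w).$$
It is decreasing for $y>0$, and for $w\le1$ it satisfies
$$n_w(w)=\int_0^{2w}G,\qquad n_w\le n_1\le n_1(0)<1.$$
We choose $K$, then $w_0\in(0,1)$, and then $R\ge2$ such that
\be\label{K}
Kn_1(1)\ge C_1+1,\qquad Kn_{w_0}(w_0)\le\gamma/2,\qquad Kn_1(R)\le\gamma/2.
\ee
Since $|G'|$ is decreasing, for $w\in[w_0,1]$ we have
\be\label{n}
-n_w'(y)\ge2\min\{y,w\}\,|G'(R+1)|\ge c\qquad\mbox{if}\quad w_0/2\le y\le R,\quad y\ne w.
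\ee

We call \emph{sites} the points $\xi$ where $\mu_\lambda$ jumps. Each site has a jump $j_\xi$, with sign $\iota_\xi$, a level $t_\xi$, and an interval $M_\xi$, as follows:
$$\begin{array}{llll}
\xi=z_k:&j_\xi=2\sigma_k,&t_\xi=0,&M_\xi=[z_k-\theta L/2,\,z_k+\theta L/2],\\[2pt]
\xi=p_k-w_k:&j_\xi=a\sigma_k,&t_\xi=\sigma_kT,&M_\xi=[p_k-R,\,p_k-w_0/2],\\[2pt]
\xi=p_k+w_k:&j_\xi=-a\sigma_k,&t_\xi=\sigma_kT,&M_\xi=[p_k+w_0/2,\,p_k+R].
\end{array}$$
For large $L$ the intervals $M_\xi$ are disjoint. Each $M_\xi$ contains the $w_0/2$-neighborhood of $\xi$, and it lies at distance at least $w_0$ from all the other sites.

Given two functions $u$ and $H$, we attach a number to each coordinate of $\lambda$:
\be\label{F}
\begin{aligned}
F_{g_k}&:=H(x_k)-2c_0\eps,\\
F_{\rho_k}&:=\sigma_k\big(u(p_k+w_k)-u(p_k-w_k)\big),\\
F_{w_k}&:=T-\sigma_ku(p_k+w_k).
\end{aligned}
\ee

\begin{defn}\label{P}
Let $\kappa>0$. The pair $(u,H)$ has property $P(\kappa)$ if $|u|\le1+a-\kappa$ and

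a) $\iota_\xi u'\ge\kappa$ a.e.\ in $M_\xi$, for every site $\xi$;

b) at the points $x\in I_k$,
$$\begin{array}{ll}
\sigma_ku(x)\ge\frac12+\kappa&\mbox{if $d(x)\ge\theta L/2$},\\[2pt]
\sigma_ku(x)\le T-\kappa&\mbox{if $\omega_k=0$, or if $\omega_k=1$ and $|x-p_k|\ge R$},\\[2pt]
\sigma_ku(x)\ge\sigma_ku(p_k+w_k)+\kappa&\mbox{if $\omega_k=1$ and $|x-p_k|\le w_0/2$};
\end{array}$$

c) each number in \eqref{F} is at least $\kappa$ when the corresponding coordinate is at the left end of its range, and at most $-\kappa$ when it is at the right end.
\end{defn}

\begin{prop}\label{p1}
If $L$ is large, there is $\kappa>0$ depending only on $s$ and $L$ such that $(u_\lambda,H[\mu_\lambda,0])$ has property $P(2\kappa)$ for every configuration $\lambda$.
\end{prop}

\begin{proof}
Each bump has mass at most $2K\eps$, and each $I_k$ contains at most one bump. By \eqref{tail}, the bumps at distance at least $\theta L/4$ from a point $x$ contribute in total at most
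\be\label{far}
C\eps^2/L\quad\mbox{to $G*|\mu_\lambda-\chi|(x)$},\qquad C\eps^2/L^2\quad\mbox{to $|u_\lambda'(x)|$}.
\ee
This applies to all the bumps if $d(x)\le\theta L/2$. In $I_k$ it applies to all the bumps except the one in $I_k$. Therefore
\be\label{dec}
\sigma_ku_\lambda(x)=\sigma_kv(x)+\omega_k\,K\eps\,n_{w_k}(x-p_k)+r(x)\qquad\mbox{in $I_k$},
\ee
with $|r|\le C\eps^2/L$ and $|r'|\le C\eps^2/L^2$, where the middle term is absent if $\omega_k=0$. Since $|v|\le1$ and $n_w\le n_1(0)<1$, we get $|u_\lambda|\le1+a-c\eps$.

a) In $M_{z_k}$ we use Lemma \ref{l3} part 3) and \eqref{far}, and we find $\sigma_ku_\lambda'\ge c\eps/L$. In the other intervals $M_\xi$ the derivative of the middle term of \eqref{dec} has size at least $c\eps$ by \eqref{n}, and it has the required sign. The derivative of the remaining terms is at most $C\eps/L$ by Lemma \ref{l3} part 4).

b) The first inequality follows from Lemma \ref{l3} part 4). For the second one, Lemma \ref{l3} part 2) and \eqref{K} give
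\be\label{low}
\sigma_ku_\lambda(x)\le1-3\gamma\eps+\gamma\eps/2+C\eps^2/L\le T-\gamma\eps.
\ee
For the third one, by \eqref{n} the middle term of \eqref{dec} is larger at $x$ than at $p_k+w_k$ by at least $c\eps$. The remaining terms differ by at most $C\eps/L$.

c) By Lemma \ref{l2} part 3) and \eqref{far},
$$\big|H[\mu_\lambda,0](x_k)-H[\chi,0](x_k)\big|\le C\eps^2/L,$$
and the claim for $F_{g_k}$ follows from Lemma \ref{l3} part 1).

Since $n_{w_k}$ is even, the middle term of \eqref{dec} does not contribute to $F_{\rho_k}$. If $\rho_k=0$ then $J_k\subset(z_k,z_k+2\theta L)$, and Lemma \ref{l3} part 3) gives $F_{\rho_k}\ge c\eps/L$. If $\rho_k=1$ we use the same estimate near $z_{k+1}$ and obtain $F_{\rho_k}\le-c\eps/L$.

If $w_k=w_0$ then, by \eqref{K}, the inequality \eqref{low} holds at $x=p_k+w_k$. Thus $F_{w_k}\ge\gamma\eps$. If $w_k=1$ then
$$\sigma_ku_\lambda(p_k+w_k)\ge1-C_1\eps+(C_1+1)\eps-C\eps^2/L\ge1,$$
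and $F_{w_k}\le-\gamma\eps$.
\end{proof}

From now on $L$ is fixed, large enough that also $a<1$ and $T>1/2$. Hence $L$ and $\kappa$ are universal.

\section{Smoothing the jumps}

Let $0<\eta\le w_0/4$. Suppose that for each site $\xi$ we are given a probability measure $m_\xi$ on $[-\eta,\eta]$. We denote by $\mu_{\lambda,m}$ the function which agrees with $\mu_\lambda$ outside the $\eta$-neighborhoods of the sites, and whose derivative is
$$D\mu_{\lambda,m}=\sum_\xi j_\xi\,m_\xi(\cdot-\xi).$$

\begin{lem}\label{l4}
There are universal constants $\eta$, $\delta_1$ with the following property. Let $\|e\|_{C^1}\le\delta\le\delta_1$, and let $u$ solve \eqref{ue} with $\mu=\mu_{\lambda,m}$. Then $(u,H[\mu,e])$ has property $P(\kappa)$, for all $\lambda$ and $m$.
\end{lem}

\begin{proof}
The sites are $2w_0$-separated, and $G$ is integrable and decreasing in $|x|$. Thus $G*|\mu-\mu_\lambda|\to0$ as $\eta\to0$, uniformly in $x$, $\lambda$ and $m$. By \eqref{du} and Lemma \ref{l2} part 3), the quantities $u-u_\lambda$ and $H[\mu,e](x_k)-H[\mu_\lambda,0](x_k)$ are uniformly small when $\eta$ and $\delta_1$ are small. In view of Proposition \ref{p1}, only a) remains to be checked.

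Fix a site $\xi$, and in $M_\xi$ write
$$u_\lambda'(x)=j_\xi G(x-\xi)+S(x),$$
where $S$ is the contribution of the other sites. These are at distance at least $w_0$ from $M_\xi$, so $|S|+|S'|\le C$. For the same reason their contribution to $G*D\mu$ differs from $S$ by at most $C\eta$, and their contribution to $G*|D\mu|$ is bounded. Moreover
$$G*m_\xi(x-\xi)\ge G(|x-\xi|+\eta).$$
The second estimate in \eqref{du} now gives, for a.e.\ $x\in M_\xi$,
\be\label{mon}
\iota_\xi u'(x)\ge(1-C\delta)\,|j_\xi|\,G(|x-\xi|+\eta)+\iota_\xi S(x)-C(\eta+\delta).
\ee
If $|x-\xi|\ge w_0/4$ we set $x^*:=x$, and we use that
$$G(|x-\xi|+\eta)\ge G(x-\xi)-C\eta.$$
Otherwise we let $x^*\in M_\xi$ be the point obtained by moving $x$ away from $\xi$ by $\eta$, and we use that $|S(x)-S(x^*)|\le C\eta$. In both cases \eqref{mon} implies
$$\iota_\xi u'(x)\ge(1-C\delta)\,\iota_\xi u_\lambda'(x^*)-C(\eta+\delta)\ge2\kappa(1-C\delta)-C(\eta+\delta).$$
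This is at least $\kappa$ when $\eta$ and $\delta_1$ are small.
\end{proof}

We fix $\eta$ as in the lemma, and we set
$$\delta:=\min\{\delta_1,\ \kappa\eta,\ \gamma\eps,\ 1/4\}.$$
Let $\varphi$ be a smooth even probability density, supported in $(-\delta,\delta)$ and nonincreasing in $[0,\infty)$, and let $\Phi(t):=\int_{-\infty}^t\varphi$. We define the odd function
$$h(t):=2\Phi(t)-1+a\,\Phi(t-T)-a\,\Phi(-t-T).$$
It takes the values $\pm1$ and $\pm(1+a)$, except in the $\delta$-neighborhoods of the levels $0$ and $\pm T$.

\section{The fixed point argument}

\begin{prop}\label{p2}
Assume that $\|e\|_{C^1(\R)}\le\delta$. For every $\omega\in\{0,1\}^\Z$ there is a solution of
\be\label{eqh}
\triangle^su=u-h(u)-e(u)\quad\mbox{in $\R$},\qquad|u|\le1+a-\kappa,
\ee
that satisfies 1), 2), 3) of Definition \ref{code} with
$$t_0=0,\qquad\ell_0=L,\qquad\ell_1=bL,\qquad\tau_0=T-\kappa,\qquad\tau_1=T+\kappa.$$
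\end{prop}

\begin{proof}
\emph{Step 1: the map.} We label the sites by $k$ and by their type, so that the labels do not depend on $\lambda$. Let $X$ be the set of all pairs $(\lambda,m)$. It is a countable product of compact intervals and of copies of the set of probability measures on $[-\eta,\eta]$, with the weak topology. Hence $X$ is a convex, compact, metrizable subset of a locally convex space.

Given $(\lambda,m)\in X$, let $u$ solve \eqref{ue} with $\mu=\mu_{\lambda,m}$, and let $H=H[\mu,e]$. We define $(\tilde\lambda,\tilde m)\in X$ as follows. To each coordinate of $\lambda$ we add the corresponding number in \eqref{F}, and we project the result onto the range of that coordinate. The measure $\tilde m_\xi$ is the one with distribution function
\be\label{tm}
y\mapsto\Phi\big(\iota_\xi(u(\xi+y)-u(\xi))\big),\qquad|y|\le\eta.
\ee
Property $P(\kappa)$ holds by Lemma \ref{l4}, and $\delta\le\kappa\eta$. Thus the function \eqref{tm} is continuous and nondecreasing, and it goes from $0$ to $1$.

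The map is continuous. Indeed, the position of each site depends on finitely many coordinates, so convergence in $X$ implies that the functions $\mu_{\lambda,m}$ converge a.e. By Lemma \ref{l1} the functions $u$ converge locally uniformly. Then the numbers \eqref{F} and the functions \eqref{tm} converge as well.

By the Schauder--Tychonoff theorem there is a fixed point $(\lambda,m)$. If $\omega$ is periodic, we pick an even period and we restrict to the pairs $(\lambda,m)$ with that period. For such pairs $\mu$ is periodic, and so is $u$ by uniqueness. Hence this convex compact subset of $X$ is invariant, and we choose the fixed point in it.

\smallskip

\emph{Step 2: $u(\xi)=t_\xi$ at all sites.} By Definition \ref{P} c), no coordinate of the fixed point is at an end of its range. Therefore all the numbers \eqref{F} vanish, that is
\be\label{zero}
u(p_k-w_k)=u(p_k+w_k)=\sigma_kT\quad\mbox{if $\omega_k=1$},\qquad H(x_k)=2c_0\eps\quad\mbox{for all $k$}.
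\ee
Since $m_\xi=\tilde m_\xi$ and $\varphi$ is even, a change of variables gives
$$\int u(\xi+y)\,dm_\xi(y)=u(\xi)+\iota_\xi\int t\varphi(t)\,dt=u(\xi).$$
Then Lemma \ref{l2} part 1) reads
$$0=H(x_k)-H(x_{k-1})=-\sum_{x_{k-1}<\xi<x_k}j_\xi\,u(\xi).$$
The sites in this sum are $z_k$ and, if $\omega_{k-1}=1$, the two ends of $J_{k-1}$. The terms of these two ends cancel by \eqref{zero}. We conclude that $u(z_k)=0$.

\smallskip

\emph{Step 3: $\mu=h(u)$.} By Step 2 and \eqref{tm},
\be\label{mu}
\mu=\mu_\lambda(\xi-)+j_\xi\,\Phi\big(\iota_\xi(u-t_\xi)\big)
\ee
in the $\eta$-neighborhood of $\xi$. By Definition \ref{P} a) this formula remains valid in all of $M_\xi$. We recall that $\delta\le\kappa$, and we distinguish three cases.

In $M_{z_k}$, properties a) and b) give $|u|\le T-\kappa$. Thus $h(u)=2\Phi(u)-1$, which agrees with \eqref{mu}.

In $M_{p_k\pm w_k}$ we have $\sigma_ku\ge1/2$. Thus $h(u)=\sigma_k(1+a\,\Phi(\sigma_ku-T))$, which again agrees with \eqref{mu}.

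At a point $x\in I_k$ outside all the intervals $M_\xi$, property b) leaves two possibilities. Either $\omega_k=1$ and $|x-p_k|<w_0/2$, and then $\sigma_ku\ge T+\kappa$ and $h(u)=\sigma_k(1+a)=\mu$. Or $1/2\le\sigma_ku\le T-\kappa$, and then $h(u)=\sigma_k=\mu$.

\smallskip

We have shown that $u=G*(h(u)+e(u))$, hence $u$ solves \eqref{eqh} in the sense of distributions. Since $h+e\in C^1$, the standard H\"older estimates (see \cite{Si}) show that $u$ is a classical solution. By a), b) and Step 2, $\sigma_ku>0$ in $I_k$. Finally, the maximum of $|u|$ in $I_k$ is at most $T-\kappa$ if $\omega_k=0$, and at least $T+\kappa$ if $\omega_k=1$.
\end{proof}

Next we pass to the potentials. We claim that
$$h(t)>t\qquad\mbox{for}\quad0<t<1+a.$$
In $[0,\delta]$ the function $h$ is concave, with $h(0)=0$ and $h(\delta)=1$, so $h(t)\ge t/\delta$. In $[\delta,1)$ we have $h\ge1$. For $t\ge1\ge T+\delta$ we have $h=1+a$. This proves the claim, and it also shows that $h'(0)>1$ and $h'(1+a)=0$. Consequently
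$$W_*(t):=(1+a)^{-2}\int_{(1+a)t}^{1+a}\big(h(\tau)-\tau\big)\,d\tau$$
is a smooth even double well potential. Its critical points in $[-1,1]$ are $-1$, $0$, $1$, and all three are nondegenerate.

Let $\beta:=1-\kappa/(1+a)<1$. A $C^1$ function on $[-\beta,\beta]$ extends to $\R$ with comparable norm. After dividing $u$ by $1+a$, Proposition \ref{p2} therefore gives a universal $\delta_*>0$ such that
\be\label{open}
\|W-W_*\|_{C^2([-\beta,\beta])}\le\delta_*\quad\Longrightarrow\quad\mbox{$W$ codes all sequences, with $t_0=0$},
\ee
and the corresponding solutions take values in $[-\beta,\beta]$.

\medskip

{\it Proof of Theorem \ref{TM}.} The function $W_*''$ is even and has zero average on $[0,1]$. We approximate it uniformly in $[-1,1]$ by an even polynomial $Q$ with the same property, and we define $W$ by
$$W''=Q,\qquad W'(0)=0,\qquad W(1)=0.$$
Then $W$ is an even polynomial, $W'(\pm1)=0$, and $W$ is as close to $W_*$ in $C^2([-1,1])$ as we wish. The critical points of $W_*$ are nondegenerate, so $W$ has the same critical points in $[-1,1]$ and it is a double well potential. The conclusion follows from \eqref{open}. \qed

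\medskip

{\it Proof of Theorem \ref{TD}.} Let $V$ be a double well potential, and let $t_0\in(-1,1)$ be a point where it attains its maximum. Choose $\zeta\in C_c^\infty(-1,1)$ with $0\le\zeta\le1$ and $\zeta=1$ in $[-\beta,\beta]$. For small $r>0$ set
$$V_r(t):=(1-\zeta(y))\,V(t)+\zeta(y)\big(V(t_0)+r^2W_*(y)\big),\qquad y:=\frac{t-t_0}r.$$
Then $V_r$ is a double well potential. The difference $V_r-V$ is supported in $[t_0-r,t_0+r]$. Since $V'(t_0)=0$, its second derivative is bounded independently of $r$. Hence $V_r\to V$ in $C^{1,\alpha}$ as $r\to0$, for every $\alpha<1$.

If $W$ is sufficiently close to $V_r$ in $C^2$, then
$$\tilde W(y):=r^{-2}\big(W(t_0+ry)-V(t_0)\big)$$
satisfies the hypothesis of \eqref{open}. If $\tilde u$ solves \eqref{eq} for $\tilde W$ and takes values in $[-\beta,\beta]$, then $t_0+r\tilde u$ solves \eqref{eq} for $W$. Thus all the potentials in a $C^2$ neighborhood of $V_r$ code all sequences. The union of these neighborhoods, over all $V$ and all small $r$, is the required set. \qed

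\begin{thebibliography}{9999}

\bibitem[A]{A} S. Amari, Dynamics of pattern formation in lateral-inhibition type neural fields, Biol. Cybernet. 27 (1977), 77--87.

\bibitem[AT]{AT} C. J. Amick, J. F. Toland, Uniqueness and related analytic properties for the Benjamin--Ono equation -- a nonlinear Neumann problem in the plane, Acta Math. 167 (1991), 107--126.

\bibitem[C]{C} X. Cabr\'e, Stable solutions to reaction-diffusion elliptic problems, arXiv:2603.03161.

\bibitem[CCM]{CCM} X. Cabr\'e, G. Csat\'o, A. Mas, Periodic solutions to integro-differential equations: variational formulation, symmetry, and regularity, preprint (2024).

\bibitem[CS1]{CS1} X. Cabr\'e, Y. Sire, Nonlinear equations for fractional Laplacians I: Regularity, maximum principles, and Hamiltonian estimates, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014), 23--53.

\bibitem[CS2]{CS2} X. Cabr\'e, Y. Sire, Nonlinear equations for fractional Laplacians II: Existence, uniqueness, and qualitative properties of solutions, Trans. Amer. Math. Soc. 367 (2015), 911--941.

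\bibitem[CSo]{CSo} X. Cabr\'e, J. Sol\`a-Morales, Layer solutions in a half-space for boundary reactions, Comm. Pure Appl. Math. 58 (2005), 1678--1732.

\bibitem[DPV]{DPV} S. Dipierro, S. Patrizi, E. Valdinoci, Chaotic orbits for systems of nonlocal equations, Comm. Math. Phys. 349 (2017), 583--626.

\bibitem[DSTV]{DSTV} S. Dipierro, J. Serra, R. Tsiamis, E. Valdinoci, Stable $s$-minimal hypersurfaces in dimensions seven and eight, arXiv:2611.17249.

\bibitem[DSV]{DSV} S. Dipierro, J. Serra, E. Valdinoci, Improvement of flatness for nonlocal phase transitions, Amer. J. Math. 142 (2020), 1083--1160.

\bibitem[FL]{FL} R. Frank, E. Lenzmann, Uniqueness of non-linear ground states for fractional Laplacians in $\R$, Acta Math. 210 (2013), 261--318.

\bibitem[M]{M} H. P. McKean, Nagumo's equation, Adv. Math. 4 (1970), 209--223.

\bibitem[PSV]{PSV} G. Palatucci, O. Savin, E. Valdinoci, Local and global minimizers for a variational energy involving a fractional norm, Ann. Mat. Pura Appl. 192 (2013), 673--718.

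\bibitem[S1]{S1} O. Savin, Rigidity of minimizers in nonlocal phase transitions, Anal. PDE 11 (2018), 1881--1900.

\bibitem[S2]{S2} O. Savin, Rigidity of minimizers in nonlocal phase transitions II, Anal. Theory Appl. 35 (2019), 1--27.

\bibitem[Si]{Si} L. Silvestre, Regularity of the obstacle problem for a fractional power of the Laplace operator, Comm. Pure Appl. Math. 60 (2007), 67--112.

\bibitem[T]{T} J. F. Toland, The Peierls--Nabarro and Benjamin--Ono equations, J. Funct. Anal. 145 (1997), 136--150.

\end{thebibliography}

\end{document}
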